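\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\renewcommand{\phi}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dom}{\operatorname{dom}}
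\newcommand{\dil}{\operatorname{dil}}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subset}

\begin{document}

\title{Spectral triples and rectifiability\\ of a compact metric space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract} Spectral triples on a compact metric space $X$ are considered
which have bounded commutators with all Lipschitz functions and finite Dixmier
trace in dimension $p$. Let $X$ have positive finite $p$-dimensional Hausdorff
measure and lie in a Banach space with the Radon--Nikodym property, for example
in $\R^N$. It is proved that such a triple can contain the $L^2$-space of this
measure if and only if $p$ is an integer and $X$ is rectifiable. For an arbitrary
$X$, the absolutely continuous part of the spectral measure is shown to
decompose into curve fragments, and every real $p\ge 1$ is realized.
\end{abstract}

\section{Introduction}

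Connes' description of a closed Riemannian $n$-manifold by its Dirac operator
\cite{Co1} rests on three facts. The Hilbert space is an $L^2$-space for the
volume measure; commutators with Lipschitz functions are bounded; and the
eigenvalues obey Weyl's law, so that the Dixmier trace of $|ds|^n$ is finite.
It is a basic problem to decide on which metric spaces this picture survives.
The spectral geometries of Buyalo \cite{Bu}, like the triples of \cite{GI},
\cite{CI2}, \cite{CIL}, aim at the last two properties and give up the first:
they act on functions on countably many points or curves.

We show that on a fractal in $\R^N$ one of the three properties has to be
given up. Together they force the dimension to be an integer and the space to be
rectifiable, and every rectifiable space has a triple with all three. This is a
measure-theoretic counterpart of Connes' reconstruction theorem \cite{Co2}, in
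which the axioms of regularity, order one, orientability and finiteness play no
role. The precise statements are in sect.~\ref{sect:triples}.

In sect.~\ref{sect:measure}, we bound Hausdorff measure, weighted with the
spectral multiplicity, by the Dixmier trace of an arbitrary triple on an
arbitrary compact metric space. Rectifiability is proved in
sect.~\ref{sect:rect}. The same argument shows that a Laplacian whose form domain
contains the Lipschitz functions can satisfy Weyl's bound for an absolutely
continuous measure only if this measure is rectifiable.

In sect.~\ref{sect:exist}, we construct triples on rectifiable spaces, give
examples which show that the hypotheses cannot be dropped, and compare the
results with earlier ones.

\section{Lipschitz spectral triples}
\label{sect:triples}

\subsection{Volume and spectral measure}
\label{subsect:def}

Throughout, $p>0$ is a real number, $X$ is a compact metric space with distance
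$|xy|$ and closed balls $B_r(x)$, and $H^p$ is the Hausdorff measure defined by
the sums $\sum(\diam F)^p$. Lipschitz functions are real-valued. By $C_p$, $c_p$
we denote positive constants which depend only on $p$.

Let $\cD$ be a self-adjoint operator with compact resolvent in a Hilbert space
$\cH$. We put $\|v\|_\cD^2=\|v\|^2+\|\cD v\|^2$, denote by $s_1\ge s_2\ge\dots$
the eigenvalues of $|ds|=(1+\cD^2)^{-1/2}$, and define the lower and upper
{\em volumes}
$$V_p^-(\cD)=\liminf_{N\to\infty}\frac1{\log N}\sum_{n\le N}s_n^p,\qquad
  V_p^+(\cD)=\limsup_{N\to\infty}\frac1{\log N}\sum_{n\le N}s_n^p.$$
The operator is {\em $p^+$-summable} if $V_p^+(\cD)<\infty$. Then every Dixmier
trace $\tr_\om(|ds|^p)$ lies between the two volumes. Let $N_\cD(\la)$ be the
number of eigenvalues of $\cD$ in $[-\la,\la]$. Weyl's bound
$N_\cD(\la)\le c\la^p$ for large $\la$ implies $V_p^+(\cD)\le c$.

A {\em Lipschitz triple} on $X$ consists of such an operator and a unital
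involutive representation of $C(X)$ in $\cH$ for which every Lipschitz function
$f$ preserves $\dom\cD$ and
\begin{equation}\label{eq:comm}
 \|[\cD,f]\|\le\Lip(f).
\end{equation}
If these commutators are merely bounded, then by the closed graph theorem
\eqref{eq:comm} holds after rescaling $\cD$. For $X\sub\R^N$ it is enough to
assume boundedness for $f\in C^1$: apply the closed graph theorem and mollify.
Dirac operators on closed manifolds and all spectral geometries of \cite{Bu}
give Lipschitz triples.

The representation is equivalent to the one in $\int^\oplus\C^{m(x)}d\mu(x)$,
where $\mu$ is a finite Borel measure on $X$, the {\em spectral measure}, and
$m:X\to\{1,2,\dots,\infty\}$ is the {\em multiplicity}.

\subsection{Main results}

A set is {\em $n$-rectifiable} if, up to an $H^n$-null set, it is covered by
countably many Lipschitz images of subsets of $\R^n$. A {\em fragment} is a
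bi-Lipschitz map $\ga$ of a compact subset of $\R$ into $X$. An {\em Alberti
representation} of a measure $\nu$ is a finite measure $P$ on fragments with
$\nu\ll\int H^1|\operatorname{im}\ga\,dP(\ga)$.

A Banach space $\fB$ has the {\em Radon--Nikodym property} (RNP) if Lipschitz
maps $\R\to\fB$ are differentiable almost everywhere. Equivalently, for each
finite measure $\nu$, every bounded operator $L^1(\nu)\to\fB$ is integration
against a bounded strongly measurable function, see \cite{DU}. The property
passes to closed subspaces, and all reflexive spaces and $\ell^1$ have it.

\begin{thm}\label{thm:main} Given a $p^+$-summable Lipschitz triple on $X$, there
is a Borel set $E\sub X$ such that $\mu|E$ is equivalent to $H^p|E$, while
$\mu|(X\sm E)$ is carried by an $H^p$-null set. Furthermore,
\begin{itemize}
 \item[(a)] $\int_Em\,dH^p\le C_pV_p^-(\cD)$;
 \item[(b)] if $H^p(E)>0$, then $p\ge1$ and $H^p|E$ has an Alberti representation;
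 \item[(c)] if $H^p(E)>0$ and $X$ has a bi-Lipschitz embedding into a Banach space
 with RNP, then $p$ is an integer and $E$ is $p$-rectifiable.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:exist} Let $E\sub X$ be an $n$-rectifiable Borel set and
$m:E\to\N$ a Borel function with $0<\int_Em\,dH^n<\infty$. There is a Lipschitz
triple on $X$ whose representation is the sum of $\int_E^\oplus\C^{m}dH^n$ and a
purely atomic one, such that $\|[\cD,f]\|=\Lip(f)$ for all Lipschitz $f$ and
$$N_\cD(\la)\le C_n\la^n\int_Em\,dH^n\quad\text{for all large }\la.$$
\end{thm}

In particular, the Connes metric of this triple is the metric of $X$. If a
representation contains $L^2(X,H^p)$, then $H^p\ll\mu$, and so $H^p(X\sm E)=0$
in Theorem~\ref{thm:main}. Thus the two theorems give

\begin{cor}\label{cor:iff} Let $X$ be a compact subset of a Banach space with RNP,
$0<H^p(X)<\infty$. A $p^+$-summable Lipschitz triple on $X$ containing the
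representation $L^2(X,H^p)$ exists if and only if $p$ is an integer and $X$ is
$p$-rectifiable.\qed
\end{cor}

For example, on the Sierpi\'nski gasket and carpet, the von Koch curve and the
four-corner Cantor set, the spectral measure of every Lipschitz triple which is
$p^+$-summable in the Hausdorff dimension $p$ is singular to $H^p$. By (b), the
same holds on any space without fragments of positive length, such as an
ultrametric space.

\section{Dixmier trace and spectral multiplicity}
\label{sect:measure}

\subsection{Eigenvalues and quantization of a measure}

We say that a measure $\nu$ on a metric space $Z$ has {\em growth $\theta$} if
there is $r_0>0$ such that $\nu(B_r(z))\le\theta r^p$ for all $z\in Z$ and
$r\le r_0$. The following lemma is our only source of eigenvalue estimates. It
needs no doubling or lower density assumption. The test functions come from
deleting one point of an optimal quantizer, a device familiar in quantization
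theory \cite{GL}.

\begin{lem}\label{lem:quant} Let a compact metric space $Z$ be a finite disjoint
union of compact sets $Z_\al$, and let $\nu\ne0$ be a finite measure of growth
$\theta$ on $Z$. Let $\cD$ be $p^+$-summable, and let $R:\cH\to L^2(Z,\nu)$ be an
operator with $\|R\|\le2$. Assume that for some $\La,\de>0$
\begin{itemize}
 \item[$(*)$] every $1$-Lipschitz function $f:Z_\al\to[-\de,\de]$, extended by zero
 to $Z$, equals $Rv$ for some $v\in\dom\cD$ with $\|v\|_\cD^2\le\La^2\nu(Z_\al)$.
\end{itemize}
Then $\nu(Z)\le C_p\theta\La^pV_p^-(\cD)$.
\end{lem}

\begin{proof} Decrease $\de$ so that distinct $Z_\al$ are at distance $\ge\de$,
and replace the metric by $\min\{|zz'|,\de\}$. This preserves the hypotheses.
Put $|\nu|=\nu(Z)$ and
$$e_n=\min_{z_1,\dots,z_n\in Z}\int\min_i|zz_i|\,d\nu(z).$$
By compactness, the minimum is attained and $e_n\searrow0$.

(1) Fix $n\ge2$ with $t=e_{n-1}-e_n>0$, take an optimal $n$-tuple, and put
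$$b_i(z)=\min_{j\ne i}|zz_j|-\min_j|zz_j|.$$
These functions are $2$-Lipschitz with values in $[0,\de]$, and $\int b_i\,d\nu\ge t$.
We have $b_i(z)>0$ only if $z_i$ is the unique nearest point to $z$. Hence the sets
$\{b_i>0\}$ are disjoint, and each lies in the piece $Z_\al$ containing $z_i$.

Fix $\al$ and signs $\ep=(\ep_i)$ indexed by those $i$ for which $z_i\in Z_\al$.
The sum $\sum\ep_ib_i$ is a difference of two maxima of functions $b_i$, so it is
$4$-Lipschitz. By $(*)$ it equals $Rv_\ep$ with
$\|v_\ep\|_\cD^2\le16\La^2\nu(Z_\al)$. Let $v_i$ be the average of $\ep_iv_\ep$ over all
signs. Then $Rv_i=b_i$, and Bessel's inequality, summed over $\al$, gives
$\sum_{i=1}^n\|v_i\|_\cD^2\le16\La^2|\nu|$. Let $W\sub\cH$ be spanned by the first
$k=\lfloor n/4\rfloor$ eigenvectors of $|ds|$. Then
$$\sum_i\dist(b_i,RW)^2\le4s_{k+1}^2\sum_i\|v_i\|_\cD^2\le64s_{k+1}^2\La^2|\nu|.$$
On the other hand, $\nu\{b_i>0\}\le2|\nu|/n$ for at least $n/2$ indices, and for these
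$\|b_i\|^2\ge nt^2/(2|\nu|)$. Since the $b_i$ are orthogonal and $\dim RW\le n/4$, the
left-hand side is at least $(n/4)\cdot nt^2/(2|\nu|)$. Therefore
$$e_{n-1}-e_n\le23\La|\nu|\,s_{\lfloor n/4\rfloor+1}/n,\qquad
  e_{2^{J+2}}\le23\La|\nu|\sum_{j\ge J}s_{2^j}.$$

(2) For large $n$, any $n$ balls of radius $r=(|\nu|/(2n\theta))^{1/p}$ carry at most half
of the measure, so $e_n\ge r|\nu|/2$. Put $\kappa=|\nu|/(\theta\La^p)$,
$a_j=2^js_{2^j}^p$ and $A_J=\sum_{i\ge0}2^{-i/2}a_{J+i}$. For large $J$ we obtain
$$c_p\kappa^{1/p}\le2^{J/p}\sum_{j\ge J}s_{2^j}=\sum_{i\ge0}(2^{-i}a_{J+i})^{1/p}
  \le C_pA_J^{1/p}.$$
The sums $\si_L=a_1+\dots+a_L$ satisfy $\si_L\le2\sum_{n\le2^L}s_n^p=O(L)$. Hence
$$c_p\kappa L-O(1)\le\sum_{J=1}^LA_J\le\sum_{i\ge0}2^{-i/2}\si_{L+i}\le4\si_{2L}+o(1).$$
As $\sum_{n\le N}s_n^p\ge\si_{2L}/2$ for $4^L\le N<4^{L+1}$, we get
$V_p^-(\cD)\ge c_p\kappa$.
\end{proof}

\subsection{The absolutely continuous part of the spectral measure}
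\label{subsect:ac}

\begin{lem}\label{lem:vectors} Consider a Lipschitz triple on $X$. Let $\nu\ll\mu$ be
a nonzero finite measure on a compact set $K\sub X$, and let $l:K\to\N$ be a
continuous function with $l\le m$ $\nu$-a.e. There is a compact set $K'\sub K$ with
$\int_{K'}l\,d\nu\ge\frac12\int_Kl\,d\nu$ and the following property. Equip
$$Z=\{(x,a):x\in K',\ 1\le a\le l(x)\}\sub X\times\N$$
with the product of $\nu$ and the counting measure, and divide it into the pieces
$Z_{j,a}=(K'\cap\{l=j\})\times\{a\}$, $a\le j$. Then $(*)$ holds with $\La=3$ for some
$\de>0$ and some $R:\cH\to L^2(Z)$ with $\|R\|\le2$.
\end{lem}

\begin{proof} Discard the level sets of $l$ of measure zero. Define $\hat Z$ and
$\hat Z_{j,a}$ in the same way with $K$ in place of $K'$. Then $L^2(\hat Z)$ is a
subrepresentation of $\cH$; let $R_0$ be the orthogonal projection onto it.
Approximate the indicator of $\hat Z_{j,a}$ by a vector from $\dom\cD$, and multiply this
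vector by a fixed Lipschitz function equal to $1$ on $\{l=j\}$ and to $0$ on the rest of $K$.
We obtain $\psi_{j,a}\in\dom\cD$, as close to the indicator as we wish, such that
$R_0\psi_{j,a}$ vanishes over $\{l\ne j\}$.

For $l(x)=j$ let $g(x)$ be the $j\times j$ matrix with entries
$g_{ba}(x)=(R_0\psi_{j,a})(x,b)$. It is close to the identity in $L^2(\nu)$. So we may
assume that $\|g-1\|\le1/2$ on a compact set $K'$ containing at least half of the measure
of each level set of $l$, and that $\|\psi_{j,a}\|^2\le2\nu\{l=j\}\le4\nu(Z_{j,a})$. Put
$(Rv)(x,\cdot)=g(x)^{-1}(R_0v)(x,\cdot)$ for $x\in K'$. Then $\|R\|\le2$, and
$R(f\psi_{j,a})=f1_{Z_{j,a}}$ for each Lipschitz function $f$ on $X$. A $1$-Lipschitz
function $Z_{j,a}\to[-\de,\de]$ extends to $X$ with the same bounds, and by \eqref{eq:comm}
$$\|f\psi_{j,a}\|_\cD\le\|\psi_{j,a}\|+\de\|\psi_{j,a}\|_\cD\le3\nu(Z_{j,a})^{1/2}$$
if $\de$ is small.
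\end{proof}

Put $\Theta(x)=\limsup_{r\to0}\mu(B_r(x))/r^p$. We recall the density theorems
\cite[2.10.19]{Fe}. If $\Theta\ge t$ on a Borel set $S$, then $tH^p(S)\le C_p\mu(S)$. If
$\Theta\le t$ on $S$, then $\mu(S)\le C_ptH^p(S)$. If $H^p(S)<\infty$, then
$\limsup_{r\to0}H^p(S\cap B_r(x))/r^p\le2^p$ for $H^p$-a.e. $x\in S$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)] If the measure $\nu$ of
Lemma~\ref{lem:vectors} has growth $\theta$ on $K$, the two lemmas give
\begin{equation}\label{eq:mult}
 \int_Kl\,d\nu\le C_p\theta V_p^-(\cD).
\end{equation}
Suppose that $\mu\{\Theta=0\}>0$. By Egorov's theorem, there is a compact set $K$ with
$\mu(K)>0$ on which $\mu|K$ has growth $\theta$ for every $\theta>0$. This contradicts
\eqref{eq:mult} with $l=1$. Thus $\mu\{\Theta=0\}=0$.

Put $E=\{0<\Theta<\infty\}$. By the density theorems, $H^p\{\Theta=\infty\}=0$, and $H^p|E$
is $\si$-finite and equivalent to $\mu|E$. Let $S\sub E$ be a Borel set of finite measure
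and $j\in\N$. The theorems of Lusin and Egorov give compact sets $K\sub S$ of almost full
measure on which $l=\min\{m,j\}$ is continuous and $\nu=H^p|K$ has growth $3^p$.
Now \eqref{eq:mult} and monotone convergence prove (a).
\end{proof}

\section{Rectifiability of the spectral measure}
\label{sect:rect}

\subsection{Fragment-wise charts}

Let $Y$ be a compact metric space with $0<H^p(Y)<\infty$, and let $\nu$ be a finite measure
on $Y$ equivalent to $H^p$. We use the following notions from \cite{BES}. Given a
Lipschitz map $\phi:Y\to\R^k$, we call $k$ Alberti representations {\em independent} if
the derivatives $(\phi\circ\ga)'$ of their fragments are nonzero and lie a.e. in $k$ respective
cones, and any nonzero vectors taken one from each cone are linearly independent.
A {\em chart} of dimension $k\ge0$ is a pair $(U,\phi)$, $\nu(U)>0$, such that $\nu|U$
has $k$ independent Alberti representations with respect to $\phi$, and no subset of $U$ of
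positive measure has more than $k$ with respect to any map.

A Borel function $g$ is an {\em upper gradient} of a Lipschitz function $f$ if
$|(f\circ\ga)'|\le(g\circ\ga)|\ga'|$ a.e. for every fragment $\ga$. An example is the
dilatation $\dil_x(f)=\lim_{r\to0}\Lip(f|B_r(x))$. We need four facts.

\begin{itemize}
 \item[(F1)] Countably many charts cover $Y$ up to a null set. Each Lipschitz function $f$
 has an upper gradient $|\nabla f|$ which is minimal $\nu$-a.e. \cite[sect.~1.2]{BES}.
 \item[(F2)] On a chart there are a linear map $f\mapsto df$ to measurable functions
 $U\to\R^k$, with $d\phi$ the identity matrix, and a Borel family of norms $|\cdot|_x$ such that
 $|\nabla f|(x)=|df(x)|_x$ a.e. (for $k=0$, this means $|\nabla f|=0$). Suppose that on a
 set $K\sub U$ we have, for some $L\ge1$,
 \begin{equation}\label{eq:norms}
  L^{-1}|\xi|\le|\xi|_x\le L|\xi|\quad\text{for all }\xi\in\R^k.
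 \end{equation}
 If $f_j\to f$ uniformly with bounded Lipschitz constants, then $df_j\to df$ weak$^*$ in
 $L^\infty(K)$ \cite[Theorems~1.2, 1.6]{BES}.
 \item[(F3)] Each Lipschitz $f$ is a uniform limit of functions $f_j$ with $|f_j|\le|f|$,
 $\Lip(f_j)\le\Lip(f)$ and $\dil_x(f_j)\to|\nabla f|(x)$ a.e. \cite[Theorem~1.5]{BES}.
 \item[(F4)] The image of $\nu|U$ under $\phi$ is absolutely continuous in $\R^k$
 (\cite{DR}, \cite[sect.~3]{DMR}), so that $k\le p$. If $k=p$, then $U$ is
 $p$-rectifiable \cite[Theorem~1.1]{BW}.
\end{itemize}

\begin{thm}\label{thm:charts} Let $Y$ and $\nu$ be as above, and let $\nu$ have finite growth
$\theta_0$. Assume that there are a $p^+$-summable operator $\cD$ in $\cH$ and a bounded
operator $R:\cH\to L^2(Y,\nu)$ such that $R(\dom\cD)$ contains all Lipschitz functions.
Then every chart has dimension $k\ge1$. If $Y$ has a bi-Lipschitz embedding into a Banach space
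with RNP, then every chart has dimension $k=p$.
\end{thm}

Here is the plan of the proof. The operator $\cD$ defines a quadratic form on Lipschitz
functions. This form need not be local, but on functions of small amplitude it is
dominated by the Dirichlet integral along fragments (Lemma~\ref{lem:local}). Consequently,
we can stretch the metric across the fragments at no cost (Lemma~\ref{lem:stretch}).
If $k<p$, stretching makes the Hausdorff measure arbitrarily large, which
Lemma~\ref{lem:quant} forbids.

\subsection{Locality at small scales}

Rescale $R$ so that $\|R\|\le2$. For a Lipschitz function $f$ on $Y$ put
$$q(f)=\min\{\|v\|_\cD^2:v\in\dom\cD,\ Rv=f\},\qquad
  \|f\|_*=\max\{\Lip(f),\|f\|_\infty\}.$$
This is the squared norm in a quotient of the Hilbert space $\dom\cD$, so $q$ satisfies the
parallelogram law. By weak compactness of balls in $\dom\cD$, it is lower semicontinuous
under uniform convergence. By the closed graph theorem, $q(f)\le A^2\|f\|_*^2$ for some $A>0$.
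We fix a chart $(U,\phi)$.

\begin{lem}\label{lem:local} Let $K\sub U$ be a compact set of positive measure on which
\eqref{eq:norms} holds. For each $\eta>0$ there are $\de>0$ and a compact set $K_1\sub K$,
$\nu(K_1)\ge\nu(K)/2$, such that
$$q(f)\le\frac{64A^2L^2}{\nu(K)}\int_K|df|^2d\nu+\eta$$
whenever $\Lip(f)\le3/4$, $|f|\le\de$, and $f$ vanishes outside the $\de$-neighborhood of $K_1$.
\end{lem}

\begin{proof} Consider the quadratic form
$$\Phi(F)=q(F)-\frac{64A^2L^2}{\nu(K)}\int_K|dF|^2d\nu$$
and let $S\in[0,A^2]$ be its supremum over $\|F\|_*\le1$. By homogeneity, there is $F$ with
$\|F\|_*<1$, $\Phi(F)\ge0$ and $\Phi(F)>S-\eta$. From $\Phi(F)\ge0$ we get
$$\nu\{x\in K:|\nabla F|(x)\ge1/4\}\le16L^2\int_K|dF|^2d\nu\le\nu(K)/4.$$

Let $F_j\to F$ be given by (F3). By (F2) and Mazur's lemma, after passing to convex
combinations of tails we may assume that $dF_j\to dF$ in $L^2(K)$. We still have
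$F_j\to F$ uniformly, $\|F_j\|_*\le\|F\|_*$, and $\limsup\dil_x(F_j)\le|\nabla F|(x)$ a.e.
Since $q$ is lower semicontinuous, for large $j$ the function $G=F_j$ satisfies
$$\Phi(G)>S-\eta,\qquad\nu\{x\in K:\dil_x(G)<1/4\}>\nu(K)/2.$$
Choose a compact subset $K_1$ of the last set with $\nu(K_1)\ge\nu(K)/2$. By compactness,
there is $r\in(0,1)$ such that $G$ is $1/4$-Lipschitz on $B_r(z)$ for all $z\in K_1$.
Put $\de=(1-\|G\|_*)r/4$.

Let $f$ be as in the statement. We claim that $\|G\pm f\|_*\le1$. The bound for the
supremum is clear. If $|xy|<r/2$, then either $f(x)=f(y)=0$, or $x$ and $y$ lie in one ball
$B_r(z)$, $z\in K_1$, where $G\pm f$ is $1$-Lipschitz. If $|xy|\ge r/2$, then the increment of
$G\pm f$ is at most $\|G\|_*|xy|+2\de\le|xy|$. This proves the claim, and the parallelogram
law gives
$$\Phi(f)=\tfrac12\bigl(\Phi(G+f)+\Phi(G-f)\bigr)-\Phi(G)<\eta.\qedhere$$
\end{proof}

\subsection{Stretching of the metric}

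Fix a compact set $K\sub U$ of positive measure on which \eqref{eq:norms} holds. Consider
a compact set $K'\sub K$ and a metric $\rho$ on $Y$. We call the pair $(K',\rho)$ a
{\em stretching} if
\begin{itemize}
 \item $\nu(K')\ge\nu(K)/2$, and $|xy|\le\rho(x,y)\le N|xy|$ for some $N$;
 \item every function $f$ which is $1$-Lipschitz for $\rho$ has $|\nabla f|\le1$ a.e. on $K'$.
\end{itemize}
Here $|\nabla f|$ refers to the original metric.

\begin{lem}\label{lem:stretch} There is $c>0$ such that if $(K',\rho)$ is a stretching and
$\nu|K'$ has growth $\theta$ on the metric space $(K',\rho)$, then $\theta\ge c$.
\end{lem}

\begin{proof} Apply Lemma~\ref{lem:local} to $K'$ with $\eta=(3/(4N))^2$, obtaining $K_1$ and
$\de$. Let $f:K_1\to[-\de,\de]$ be $1$-Lipschitz for $\rho$. Extend it to $Y$ with the same
Lipschitz constant and truncate the extension between $-w$ and $w$, where
$w=\max\{\de-\rho(\cdot,K_1),0\}$. The resulting function, again denoted by $f$, is unchanged
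on $K_1$ and is $1$-Lipschitz for $\rho$. Hence $|df|\le L$ a.e. on $K'$.
Lemma~\ref{lem:local} applies to $3f/(4N)$ and gives
$$q(f)\le64A^2L^4+1.$$
Thus $(*)$ holds for $Z=(K_1,\rho)$, for $R$ followed by restriction to $K_1$, and for
$\La^2=4(64A^2L^4+1)/\nu(K)$. By Lemma~\ref{lem:quant},
$\nu(K)/4\le C_p\theta\La^pV_p^-(\cD)$. Since $\La$ does not depend on the stretching,
the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charts}] Let $0<\ep<1$. If $k=0$, then $K'=K$ and
$\rho(x,y)=|xy|/\ep$ form a stretching with growth $\theta_0\ep^p$. This contradicts
Lemma~\ref{lem:stretch} for small $\ep$. Thus $k\ge1$.

For the second assertion, which is bi-Lipschitz invariant, we may assume that $Y$ is a
subset of a separable real Banach space $\fB$ with RNP.

(1) We first differentiate the inclusion $Y\to\fB$. Regard each $\zeta\in\fB^*$ as a Lipschitz
function on $Y$, and let $\partial_i\zeta$ be the components of $d\zeta$. For $h\in L^1(K)$, the
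functional $\zeta\mapsto\int_Kh\,\partial_i\zeta\,d\nu$ is weak$^*$ sequentially continuous by
(F2). As $\fB$ is separable, it is given by an element of $\fB$, of norm at most $L\|h\|_1$.
We obtain $k$ bounded operators $L^1(K)\to\fB$. By RNP, there is a bounded strongly
measurable family of linear maps $\Xi(x):\R^k\to\fB$ such that for every $\zeta\in\fB^*$
$$d\zeta=\zeta\circ\Xi\quad\text{a.e. on }K.$$

(2) Choose finitely many disjoint compact sets $K^j\sub K$, whose union $K'$ has measure at least
$\nu(K)/2$, and linear maps $\Xi_j:\R^k\to\fB$ with $\|\Xi-\Xi_j\|\le\ep/L$ on $K^j$.
Let $\chi_j$ be a Lipschitz function equal to $1$ near $K^j$ and to $0$ near $K'\sm K^j$. Put
$$\Psi(y)=y-\sum_j\chi_j(y)\Xi_j\phi(y),\qquad
  \rho(x,y)=\max\{|xy|,\|\Psi(x)-\Psi(y)\|/\ep\}.$$
We show that $(K',\rho)$ is a stretching. The map $\Psi$ is Lipschitz. Take a sequence of unit
functionals $\zeta_i$ which norms $\fB$. On $K^j$ we have
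$d(\zeta_i\circ\Psi)=\zeta_i\circ(\Xi-\Xi_j)$ a.e. Hence there is a Borel set $K''\sub K'$
of full measure on which $|\nabla(\zeta_i\circ\Psi)|\le\ep$ for all $i$. For any fragment $\ga$,
the map $\Psi\circ\ga$ is differentiable a.e., and a.e. on $\ga^{-1}(K'')$
$$\|(\Psi\circ\ga)'\|=\sup_i|(\zeta_i\circ\Psi\circ\ga)'|\le\ep|\ga'|.$$
Thus if $f$ is $1$-Lipschitz for $\rho$, the function equal to $1$ on $K''$ and to $\Lip(f)$
elsewhere is an upper gradient of $f$. Therefore $|\nabla f|\le1$ a.e. on $K'$.

(3) Let $x\in K^j$, and let $r$ be smaller than the distances between the sets $K^i$. If
$y\in K'$ and $\rho(x,y)\le r$, then $y\in K^j$, $\|y-x\|\le r$, and
$$\|y-x-\Xi_j(\phi(y)-\phi(x))\|\le\ep r.$$
So $y-x$ lies within $\ep r$ of the ball of radius $2r$ in the subspace $\Xi_j\R^k$.
That ball is covered by $(5/\ep)^k$ balls of radius $\ep r$. Hence the $\rho$-ball of radius $r$ in
$K'$ is covered by $(5/\ep)^k$ sets of diameter at most $4\ep r$ in the original metric.
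It follows that $\nu|K'$ has growth $5^k4^p\theta_0\ep^{p-k}$ on $(K',\rho)$.
By Lemma~\ref{lem:stretch}, this number stays away from zero as $\ep\to0$. Thus $k\ge p$,
and $k=p$ by (F4).
\end{proof}

\subsection{Applications to Dirac operators and Laplacians}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b),(c)] By (a), $H^p(E)<\infty$. Any Borel set
$S\sub E$ of positive measure contains a compact set $Y$ of positive measure on which
$\nu=H^p|Y$ has growth $3^p$. After shrinking $Y$, Lemma~\ref{lem:vectors} with $l=1$ provides
an operator $R$ as in Theorem~\ref{thm:charts}. By (F1), $Y$ has a chart $(U,\phi)$, and its
dimension satisfies $1\le k\le p$. So $p\ge1$, and $H^p|U$ has an Alberti representation.
In case (c) we have $k=p$, so $p$ is an integer and $U$ is $p$-rectifiable by (F4). Since $S$ was
arbitrary, countably many such sets $U$ exhaust $E$.
\end{proof}

Theorem~\ref{thm:charts} does not involve commutators, and it applies equally to
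second order operators, local or not.

\begin{cor}\label{cor:laplace} Let $X$ be a compact subset of a Banach space with RNP, and
let $\mu\ne0$ be a finite measure on $X$ vanishing on $H^p$-null sets. Let $\Delta\ge0$ be a
self-adjoint operator in $L^2(X,\mu)$ with compact resolvent whose form domain contains the
Lipschitz functions. If $N_\Delta(\la)=O(\la^{p/2})$, then $p$ is an integer and $\mu$ is
carried by a $p$-rectifiable set.
\end{cor}

\begin{proof} The operator $\cD=\Delta^{1/2}$ is $p^+$-summable. For a compact set $K$ with
$\mu(K)>0$, let $R$ be the restriction to $K$. Then $R(\dom\cD)$ contains the Lipschitz
functions on $K$, and by the closed graph theorem $(*)$ holds with some $\La$ depending on $K$.
As in sect.~\ref{subsect:ac}, Lemma~\ref{lem:quant} gives $\mu\{\Theta=0\}=0$, while
$\mu\{\Theta=\infty\}=0$ by assumption. Hence $\mu$ is exhausted by compact sets $Y$ with
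$H^p(Y)<\infty$ on which it has finite growth and is equivalent to $H^p$. Apply
Theorem~\ref{thm:charts}, (F1) and (F4) to each of them.
\end{proof}

\section{Existence of triples of finite volume}
\label{sect:exist}

\subsection{The wavelet construction}

We use piecewise affine wavelets, as in \cite{Al}. Let $(\Omega,\nu)$ be a finite measure space
and $b\ge2$. Let $\cQ_j$, $j\ge j_0$, be finite partitions of $\Omega$ into sets of positive
measure, each refining the previous one, which generate the $\si$-algebra up to null sets.
An element $I\in\cQ_j$ is a {\em cube} of size $\ell(I)=b^{-j}$; we write $J\sub I$ if $J$ is $I$
or its descendant. Given a map $\phi:\Omega\to\R^k$, we call $w=a+\xi\cdot\phi$, where
$a\in\C$, $\xi\in\C^k$, an {\em affine} function of slope $|w'|=|\xi|$. Assume that for a
constant $A$, all cubes $I$ and all affine $w$
\begin{equation}\label{eq:affine}
 \diam\phi(I)\le A\ell(I),\qquad
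 \ell(I)^2|w'|^2\nu(I)\le A^2\min_{c\in\C}\int_I|w-c|^2d\nu.
\end{equation}

Let $P_I$ be the orthogonal projection in $L^2(\Omega)$ onto the functions $w1_I$ with $w$ affine.
Put $\Pi_J=\sum_{J'}P_{J'}-P_J$, the sum being over the children of $J$. These are mutually
orthogonal projections, and $1_I-P_I=\sum_{J\sub I}\Pi_J$.

Fix a family $\cG\supset\cQ_{j_0}$ of cubes which is closed under taking parents. Let
$\cH_\cG\sub L^2(\Omega)$ consist of the functions which are affine on each cube outside $\cG$.
It is the orthogonal sum of the ranges of $P_I$, $I\in\cQ_{j_0}$, and of $\Pi_J$, $J\in\cG$.
We define a self-adjoint operator in $\cH_\cG$ by
$$T=\sum_{I\in\cG}\ell(I)^{-1}(1_I-P_I).$$
It vanishes on the summands of the first kind, and on the range of $\Pi_J$ it is multiplication by
a number between $\ell(J)^{-1}$ and $2\ell(J)^{-1}$.

\begin{pro}\label{pro:wavelet} Let $g$ be a bounded real measurable function which is constant on
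each cube outside $\cG$. Assume that there are affine functions $L_J$, $J\in\cG$, of slope at most
$\beta$ such that for every cube $I$
\begin{equation}\label{eq:carleson}
 \sum_{J\in\cG,\ J\sub I}\ell(J)^{-2}\int_J|g-L_J|^2d\nu\le\beta^2\nu(I).
\end{equation}
Then $g$ preserves $\dom T$, and $\|[T,g]\|\le C\beta$, where $C$ depends only on $A$.
\end{pro}

\begin{proof} We may take $\beta=1$. Let $T_N$ be the part of the sum defining $T$ with
$\ell(I)\ge b^{-N}$. It suffices to bound $[T_N,g]$ uniformly in $N$, because $u\in\dom T$ if and
only if $\sup_N\|T_Nu\|<\infty$. We have
$$[1_I-P_I,g]=(1_I-P_I)gP_I-P_Ig(1_I-P_I),$$
and the two terms are adjoint. So we have to show that for $u,v\in\cH_\cG$
\begin{equation}\label{eq:goal}
 \sum_{I,J\in\cG,\ J\sub I}\ell(I)^{-1}\|\Pi_J(gP_Iu)\|\,\|\Pi_Jv\|\le C\|u\|\,\|v\|.
\end{equation}
Write $P_Iu=w_I1_I$ with $w_I$ affine, and put $\om_I=\ell(I)|w_I'|$ and
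$\beta_J=\ell(J)^{-1}\|g-L_J\|_{L^2(J)}$. For a fixed $z\in J$, the function $gw_I$ differs from
$$(g-L_J)w_I+(L_J-L_J(z))(w_I-w_I(z))$$
by an affine function, which $\Pi_J$ annihilates. Hence
\begin{equation}\label{eq:two}
 \frac{\|\Pi_J(gP_Iu)\|}{\ell(I)}\le\frac{\ell(J)}{\ell(I)}\beta_J\sup_I|w_I|
 +A^2\frac{\ell(J)^2}{\ell(I)^2}\om_I\nu(J)^{1/2}.
\end{equation}

(1) By \eqref{eq:affine},
$\nu(I)\sup_I|w_I|^2\le C\int_I|w_I|^2\le C\sup_I|w_I|\int_I|u|$. Thus $\sup_I|w_I|\le CM_J$,
where $M_J$ is the largest mean value of $|u|$ over the cubes containing $J$. The first term in
\eqref{eq:two} therefore contributes at most $C(\sum_J\beta_J^2M_J^2)^{1/2}\|v\|$ to
\eqref{eq:goal}. Let $u^*$ be the maximal function of $|u|$ with respect to the cubes. Applying
\eqref{eq:carleson} to the maximal cubes on which the mean of $|u|$ exceeds $t$, we get
$\sum_{M_J>t}\beta_J^2\le\nu\{u^*>t\}$. Integration in $t$ and Doob's inequality give
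$\sum_J\beta_J^2M_J^2\le\|u^*\|^2\le4\|u\|^2$.

(2) In the second term, sum first over the pairs with $\ell(J)=b^{-s}\ell(I)$ for a fixed $s$,
using the Cauchy--Schwarz inequality, and then over $s\ge0$. The contribution is at most
$C(\sum_I\om_I^2\nu(I))^{1/2}\|v\|$. Let $u_J$ be the ordinary martingale difference of $u$ on $J$,
and let $h$ be $w_I$ minus its mean value over $I$. By \eqref{eq:affine}, and since $u_J$ has
mean zero,
$$\om_I^2\nu(I)\le A^2\int_I|h|^2=A^2\sum_{J\sub I}\langle u_J,h\rangle
  \le A^3\om_I\sum_{J\sub I}\frac{\ell(J)}{\ell(I)}\nu(J)^{1/2}\|u_J\|.$$
Consequently,
$$\om_I\nu(I)^{1/2}\le A^3\sum_{s\ge0}b^{-s}
  \Bigl(\sum_{J\sub I,\ \ell(J)=b^{-s}\ell(I)}\|u_J\|^2\Bigr)^{1/2},$$
and Minkowski's inequality gives $(\sum_I\om_I^2\nu(I))^{1/2}\le2A^3\|u\|$.
\end{proof}

\subsection{Rectifiable sets}

\begin{proof}[Proof of Theorem~\ref{thm:exist}] (1) Let $F\sub\R^n$ be a compact set of Lebesgue
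measure $|F|>0$. Let $\Omega$ be the union of the half-open dyadic cubes of side $2^{-j_0}$ which meet
$F$, where $j_0$ is so large that $|\Omega|\le2|F|$. We use the dyadic cubes in $\Omega$, Lebesgue
measure and $\phi(x)=x$, and let $\cG$ consist of the cubes meeting $F$. The maximal cubes
$W\notin\cG$ partition $\Omega\sm F$, and
$$\cH_\cG=L^2(F)\oplus\bigoplus_W\C^{n+1}.$$
Choose $x_W\in F$ in the parent of $W$. Represent $f\in C(F)$ as multiplication by the function $g$
equal to $f$ on $F$ and to $f(x_W)$ on $W$. This representation is the sum of $L^2(F)$ and a purely
atomic one.

Let $f$ be $1$-Lipschitz, and extend it to a $1$-Lipschitz function on $\R^n$. Let $L_J$ be its best
affine approximation in $L^2(J)$. By \eqref{eq:affine}, the slope of $L_J$ is at most $C_n$.
Dorronsoro's theorem (\cite{Do}, see also \cite{DS}) states that
$$\sum_{J\sub I}\ell(J)^{-2}\int_J|f-L_J|^2\le C_n|I|$$
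for each dyadic cube $I$. Furthermore, $|g-f|\le2\sqrt n\,\ell(W)$ on $W$, and each $J\in\cG$ which
meets $W$ contains $W$ properly. Thus
$$\sum_{J\in\cG,\ J\sub I}\ell(J)^{-2}\int_J|g-f|^2
  \le\sum_{W\sub I}4n\,\ell(W)^2|W|\sum_{J\supsetneq W}\ell(J)^{-2}\le4n|I|.$$
By Proposition~\ref{pro:wavelet}, $\|[T,g]\|\le C_n$. Counting cubes, we see that $T+2^{j_0}$ has at
most $C_n|F|\la^n$ eigenvalues in $[0,\la]$, for {\em every} $\la>0$.

(2) By Kirchheim's theorem \cite{Ki}, a rectifiable set of finite measure is, up to a null set, a
countable disjoint union of compact sets, each $2$-bi-Lipschitz equivalent to a subset of an
$n$-dimensional normed space. By John's theorem, each is $C_n$-bi-Lipschitz equivalent to a compact
set $F\sub\R^n$. Decompose in this way all sets $\{m\ge a\}$, $a\in\N$, take the direct sum of the
operators from (1) over all pieces of positive measure, and divide it by a suitable constant $C_n$.
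We obtain a Lipschitz triple with the required representation and
$N_\cD(\la)\le C_n\la^n\int_Em\,dH^n$.

(3) Finally, add the following triple of Christensen and Ivan \cite[Theorem~3.1]{CI2}. For a dense
sequence of pairs $(x_i,y_i)$ of distinct points of $X$, let $f$ act in the $i$-th copy of $\C^2$ by
$\operatorname{diag}(f(x_i),f(y_i))$, and put
$$\cD_i=\begin{pmatrix}2^i&|x_iy_i|^{-1}\\ |x_iy_i|^{-1}&-2^i\end{pmatrix}.$$
The sum $\bigoplus\cD_i$ has $O(\log\la)$ eigenvalues in $[-\la,\la]$, and its commutator with $f$ has
norm exactly $\Lip(f)$.
\end{proof}

\subsection{Spaces of non-integer dimension}

The next proposition shows that the bound $p\ge1$ in Theorem~\ref{thm:main}(b) is exact, and that the
embedding cannot be omitted from (c). The spaces are those of Laakso \cite{La}.

\begin{pro}\label{pro:laakso} For every real $p\ge1$ there is a compact metric space $X$ with
$0<H^p(X)<\infty$ which has a Lipschitz triple in $L^2(X,H^p)$ with $N_\cD(\la)=O(\la^p)$.
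\end{pro}

\begin{proof} Choose a bounded sequence $n_j\in\N$ with $n_1\cdots n_j$ comparable to $2^{j(p-1)}$.
Let $\Omega=[0,1]\times\prod_j\{1,\dots,n_j\}$, with points $z=(t,a)$ and the product $\nu$ of the
uniform probability measures. A cube of size $2^{-j}$, $j\ge0$, is obtained by fixing $a_1,\dots,a_j$
and a dyadic interval of length $2^{-j}$ for $t$. Its measure is comparable to $2^{-jp}$. We take
$\phi(t,a)=t$, so that \eqref{eq:affine} holds, and let $\cG$ consist of all cubes. Then
$N_T(\la)=O(\la^p)$.

Let $W_j\sub[0,1]$ be the set of odd multiples of $2^{-j}$. Let $\cF$ consist of the continuous real
functions on $\Omega$ which are $1$-Lipschitz in $t$ and, for every $j$, do not depend on $a_j$ when
$t\in W_j$. Put $|zz'|=\sup_{f\in\cF}|f(z)-f(z')|$, and let $X$ be the corresponding metric space.
Changing $a_i$ moves a point by at most $2\dist(t,W_i)\le2^{1-i}$. Hence $X$ is compact, a cube $I$
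has diameter at most $3\ell(I)$, and $\cF$ is the set of $1$-Lipschitz functions on $X$. The
functions $t$ and $\dist(t,W_i)1_{\{a_i=c\}}$ belong to $\cF$. They show that $\Omega\to X$ is
injective outside a null set, and that in a ball of radius less than $2^{-j-1}$ at most one of
$a_1,\dots,a_j$ can vary. Such a ball meets a bounded number of cubes of size $2^{-j}$. Therefore
$\nu(B_r(z))$ is comparable to $r^p$ for $r\le1$, and $\nu$ is comparable to $H^p$.

It remains to verify \eqref{eq:carleson} for $f\in\cF$. Let $h=\partial_tf$, and let $h_j$ be its
conditional expectation on the cubes of size $2^{-j}$. Define $f_j$ by averaging $f$ over all $a_i$
with $i>j$ and interpolating linearly in $t$ between the multiples of $2^{-j}$. Then $f_j\to f$
uniformly, and on a cube $J$ of size $2^{-j}$ the function $f_j$ is affine with derivative $h_j$,
$|h_j|\le1$. We take it as $L_J$.

On $J$, the function $u=f_{j+1}-f_j$ has derivative $h_{j+1}-h_j$. Its average over $a_{j+1}$
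vanishes at the endpoints of the interval of $J$. At the midpoint, which lies in $W_{j+1}$, it does
not depend on $a_{j+1}$. Integrating from an endpoint to the midpoint and then from the midpoint, we
get $\|u\|_{L^2(J)}\le2^{1-j}\|h_{j+1}-h_j\|_{L^2(J)}$. Thus for a cube $I$ with $\ell(I)\ge2^{-j}$
$$2^j\|f-f_j\|_{L^2(I)}\le2\sum_{s\ge0}2^{-s}\|h_{j+s+1}-h_{j+s}\|_{L^2(I)}.$$
The martingale differences are orthogonal, so the sum of the squares of the left-hand sides over these
$j$ is at most $16\|h\|_{L^2(I)}^2\le16\nu(I)$. This is \eqref{eq:carleson} with $\beta=4$, and a
multiple of $T$ is the required operator.
\end{proof}

\subsection{The Cantor set}

Let $X$ be the middle-third Cantor set, $p=\log2/\log3$. By Theorem~\ref{thm:main} and
sect.~\ref{subsect:def}, no $p^+$-summable operator in $L^2(X,H^p)$ has bounded commutators with all
$C^1$-functions. A slight weakening of either requirement changes the answer.

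\begin{pro}\label{pro:cantor} In $L^2(X,H^p)$ there are
\begin{itemize}
 \item[(i)] a self-adjoint operator with $N(\la)=O(\la^p)$ which has bounded commutators with all
 functions of class $C^{1,\al}$, for every $\al>0$;
 \item[(ii)] a Lipschitz triple with $N(\la)=O(\la^p\log^{2p}\la)$.
\end{itemize}
\end{pro}

\begin{proof} Take the triadic pieces of $X$ as cubes, let $\cG$ contain all of them, and put
$b=3$, $\phi(x)=x$. Then \eqref{eq:affine} holds by self-similarity. If $g\in C^{1,\al}$, then
$|g-L_J|\le C\ell(J)^{1+\al}$ on $J$ for a Taylor polynomial $L_J$, and \eqref{eq:carleson} follows.
So $T$ satisfies (i). For (ii) we use an operator of the type introduced in \cite{CI1}. The conditional
expectation $E_j$ on the cubes of size $3^{-j}$ satisfies $\|[E_j,f]\|\le2\cdot3^{-j}\Lip(f)$, so a
multiple of $\sum_{j\ge1}j^{-2}3^j(1-E_j)$ has the stated properties.
\end{proof}

The triple in (ii) has dimension $p$ in the sense of \cite{Bu}. Thus the obstruction is not visible in
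the dimension, but only in the Dixmier trace.

\subsection{Comparison with other results}

Theorem~\ref{thm:main}(a) is a counterpart, for arbitrary operators, of the estimate of $H^p(X)$ by the
Dixmier trace of a spectral geometry in \cite[sect.~4.2]{Bu}. In $\R^N$, lower bounds for the Dixmier
trace in terms of the spectral measure go back to Voiculescu's work on quasicentral approximate units
\cite{Vo} and Connes' inequality \cite[IV.2]{Co1}; for fractional dimensions $p>1$ see \cite{DV}.
Those bounds are finite on self-similar fractals, and so do not distinguish them from manifolds. The
triples of \cite{GM} act in $L^2$ of an Ahlfors regular measure, but their eigenvalues grow only
logarithmically.

In geometric measure theory, the closest result known to us is due to Merlo \cite{Me}; see also
\cite{Ba}. There, integrality of the dimension and rectifiability of a measure in $\R^N$ are deduced
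from approximation of Lipschitz functions, in small balls, by elements of a fixed finite-dimensional
space, a condition which originates in \cite{DS}. Our hypothesis provides only a global count of
eigenvalues, and no local approximation is assumed. The comparison of the chart dimension with the
Hausdorff dimension in step (3) of the proof of Theorem~\ref{thm:charts} follows the idea of the
non-embedding theorems of \cite{Ch}, \cite{CK}, where a Poincar\'e inequality is assumed.

We do not determine the best constant in Theorem~\ref{thm:main}(a). For spaces which embed in no Banach
space with RNP, part (b) gives a necessary condition, and a geometric characterization remains open.

\begin{thebibliography}{DMR}

\bibitem[Al]{Al} B.~Alpert, A class of bases in $L^2$ for the sparse representation of integral
operators, SIAM J. Math. Anal. 24 (1993), 246--262.

\bibitem[Ba]{Ba} D.~Bate, Qualitative WALA, Alberti representations and Lipschitz differentiability,
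arXiv:2611.29700.

\bibitem[BES]{BES} D.~Bate, S.~Eriksson-Bique, E.~Soultanis, Fragment-wise differentiable structures,
arXiv:2402.11284.

\bibitem[BW]{BW} D.~Bate, J.~Weigt, Alberti representations and rectifiability of metric spaces,
arXiv:2501.02948.

\bibitem[Bu]{Bu} S.~Buyalo, Spectral geometries on a compact metric space, arXiv, October 2017.

\bibitem[Ch]{Ch} J.~Cheeger, Differentiability of Lipschitz functions on metric measure spaces,
Geom. Funct. Anal. 9 (1999), 428--517.

\bibitem[CK]{CK} J.~Cheeger, B.~Kleiner, Differentiability of Lipschitz maps from metric measure spaces
to Banach spaces with the Radon--Nikod\'ym property, Geom. Funct. Anal. 19 (2009), 1017--1028.

\bibitem[CI1]{CI1} E.~Christensen, C.~Ivan, Spectral triples for AF $C^*$-algebras and metrics on the
Cantor set, J. Operator Theory 56 (2006), 17--46.

\bibitem[CI2]{CI2} E.~Christensen, C.~Ivan, Sums of two dimensional spectral triples,
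Math. Scand. 100 (2007), 35--60.

\bibitem[CIL]{CIL} E.~Christensen, C.~Ivan, M.~Lapidus, Dirac operators and spectral triples for some
fractal sets built on curves, Adv. Math. 217 (2008), 42--78.

\bibitem[Co1]{Co1} A.~Connes, Noncommutative geometry, Academic Press, 1994.

\bibitem[Co2]{Co2} A.~Connes, On the spectral characterization of manifolds,
J. Noncommut. Geom. 7 (2013), 1--82.

\bibitem[DS]{DS} G.~David, S.~Semmes, Analysis of and on uniformly rectifiable sets,
Amer. Math. Soc., 1993.

\bibitem[DV]{DV} G.~David, D.~Voiculescu, $s$-numbers of singular integrals for the invariance of
absolutely continuous spectra in fractional dimensions, J. Funct. Anal. 94 (1990), 14--26.

\bibitem[DMR]{DMR} G.~De Philippis, A.~Marchese, F.~Rindler, On a conjecture of Cheeger,
arXiv:1607.02554.

\bibitem[DR]{DR} G.~De Philippis, F.~Rindler, On the structure of $\mathcal A$-free measures and
applications, Ann. of Math. 184 (2016), 1017--1039.

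\bibitem[DU]{DU} J.~Diestel, J.~Uhl, Vector measures, Amer. Math. Soc., 1977.

\bibitem[Do]{Do} J.~Dorronsoro, A characterization of potential spaces,
Proc. Amer. Math. Soc. 95 (1985), 21--31.

\bibitem[Fe]{Fe} H.~Federer, Geometric measure theory, Springer, 1969.

\bibitem[GM]{GM} D.~Gerontogiannis, B.~Mesland, The logarithmic Dirichlet Laplacian on Ahlfors regular
spaces, arXiv:2309.16636.

\bibitem[GL]{GL} S.~Graf, H.~Luschgy, Foundations of quantization for probability distributions,
Lecture Notes in Math. 1730, Springer, 2000.

\bibitem[GI]{GI} D.~Guido, T.~Isola, Dimensions and singular traces for spectral triples, with
applications to fractals, J. Funct. Anal. 203 (2003), 362--400.

\bibitem[Ki]{Ki} B.~Kirchheim, Rectifiable metric spaces: local structure and regularity of the
Hausdorff measure, Proc. Amer. Math. Soc. 121 (1994), 113--123.

\bibitem[La]{La} T.~Laakso, Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e
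inequality, Geom. Funct. Anal. 10 (2000), 111--123.

\bibitem[Me]{Me} A.~Merlo, On the WALA conjecture, Alberti representations and applications,
arXiv:2605.29804.

\bibitem[Vo]{Vo} D.~Voiculescu, Some results on norm-ideal perturbations of Hilbert space operators,
J. Operator Theory 2 (1979), 3--37.

\end{thebibliography}

\end{document}
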